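\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dep}{dep}
\newcommand{\Pol}{\mathcal{P}}

\begin{document}

\title{Uniqueness of truncated signature for lattice paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-trivial element of the $k$th term of the lower central
series of a free group has length at least a constant times
$k\exp(c\sqrt{\log k})$, where $c>0$ is absolute. Equivalently, a lattice path
of length $L$ without backtracking is determined, among such paths, by the first
$O(L\exp(-c\sqrt{\log L}))$ terms of its signature. Thus the linear bounds of
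Fox, Hambly--Lyons and Malestein--Putman are not of the right order. The proof
treats the terms of the signature as moments of a winding function with values
$0,\pm1$, and localises this function by multiplying it by polynomials.
\end{abstract}

\maketitle
{\small\textit{Keywords}: Signature of a path; Lower central series;
Winding number; Fox calculus.}

\section{Introduction}

The iterated integrals of a path, collected into a tensor series, form its
signature. K.T. Chen \cite{Chen} showed that this series determines an
irreducible piecewise regular path, and Hambly and Lyons \cite{HL} extended this
to paths of bounded variation. Among paths of a given length on the integer
lattice, finitely many terms already suffice, and one may ask how many. As
lattice paths without backtracking are the elements of a free group, this is
also a classical question on the lower central series.

We shall do two things:

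1. Show that the shortest non-trivial word in the $k$th term of the lower
central series has length superlinear in $k$.

2. Deduce that $o(L)$ terms of the signature distinguish the lattice paths of
length at most $L$.

Let $F$ be the free group on $x_1,\ldots,x_r$, where $r\ge2$. Put $\gamma_1=F$
and $\gamma_{k+1}=[\gamma_k,F]$, and let $\alpha(k)$ be the least length of a
non-trivial element of $\gamma_k$. In 1953 Fox \cite{Fox} obtained
$\alpha(k)\ge k/2$ from his free differential calculus. Hambly and Lyons
\cite{HL} found a linear bound by developing the path into hyperbolic space, and
Malestein and Putman \cite{MP} proved $\alpha(k)\ge k$. In the other direction,
Elkasapy and Thom \cite{ET} showed that $\alpha(k)=O(k^{1.442})$, and Elkasapy
\cite{El} lowered the exponent to $1.4404\ldots$. As far as we know, all
previous lower bounds are linear, and it was open whether $\alpha(k)/k$ is
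bounded.

We identify $w\in F$ with the path in $\mathbb{Z}^r$ that starts at $0$ and
follows the letters of $w$, and we write $S(w)$ for its signature. The
\emph{depth} $\dep(w)$ is the lowest degree in which $S(w)-1$ has a non-zero
term. By a theorem of Magnus and Witt \cite{MKS}, $w\in\gamma_k$ exactly when
$\dep(w)\ge k$.

\begin{thm}\label{thm:main}
There are constants $c,C>0$, independent of $r$, such that every $w\in F$ of
length $n\ge1$ satisfies
\[
\dep(w)\le Cn\,e^{-c\sqrt{\log n}}.
\]
\end{thm}

\begin{cor}\label{cor:girth}
There is an absolute constant $c'>0$ such that, for all $k\ge1$,
\[
\alpha(k)\ge c'k\,e^{c\sqrt{\log k}}.
\]
In particular, $\alpha(k)/k$ tends to infinity faster than any power of
$\log k$.
\end{cor}

Our starting point is an idea of Boedihardjo, Ni and Qian \cite{BNQ}. They used
Green's theorem to identify terms of the signature of a planar loop with moments
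of its winding number. Uniqueness for simple curves follows because these
moments cannot all vanish when the winding number jumps by one across an arc.
Winding numbers of projections of the signature curve also appear in a recent
proof of the Hambly--Lyons theorem \cite{STT}.

The planar winding number of a word may be identically zero. However, a reduced
word is always a simple path in the Cayley tree of $F$. On the tree, the jump of
the winding number is replaced by the Fox derivative. It takes the values
$0,\pm1$, and its moments against all polynomials of degree less than
$\dep(w)-1$ vanish. We take a shortest counterexample to Theorem \ref{thm:main}
and multiply its Fox derivative by polynomials until only a few points remain,
keeping the values $\pm1$ and almost all of the vanishing moments. Periodic
stretches are the one obstruction to this, and they are treated separately. A
moment argument on the remaining points then shows that $w$ commutes with a
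conjugate of a shorter word, which is impossible.

Two special families of words have been studied before. If $w=uv^{-1}$ with $u$
and $v$ positive, then $\dep(w)=O(\sqrt n)$ by the work of Krasikov and Roditty
\cite{KR} on reconstruction from subsequences. The use of a polynomial to single
out a point of a signed set comes from that subject (see also \cite{KLS}), and
our use of Newton's identities is the classical bound in the
Prouhet--Tarry--Escott problem \cite{Bor}. A non-trivial word in $k$ letters
that becomes trivial when any one letter is deleted is called Brunnian. Such a
word lies in $\gamma_k$, and its length is known to be at least of order
$k2^{\sqrt{\log_2k}}$ \cite{GG,FA}. Corollary \ref{cor:girth} gives a bound of
the same shape, with a much smaller constant, on all of $\gamma_k$.

\section*{Uniqueness of signature}

In terms of paths, Theorem \ref{thm:main} strengthens the lattice theorem of
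\cite{HL} as follows.

\begin{thm}\label{thm:unique}
Let $u$ and $v$ be lattice paths in $\mathbb{Z}^r$ that start at $0$, do not
backtrack and have length at most $L$, where $L\ge1$. If $S(u)$ and $S(v)$ agree
in all degrees up to $2CL\,e^{-c\sqrt{\log L}}$, then $u=v$.
\end{thm}

We do not determine the true order of $\alpha(k)$. In particular, we do not
prove that $\alpha(k)\ge k^{1+\varepsilon}$ for some $\varepsilon>0$.

The article is arranged in the following way.

Section 2 collects what we need on words, signatures and winding numbers.

Section 3 contains the proof of Theorem \ref{thm:main}.

Section 4 derives Corollary \ref{cor:girth} and Theorem \ref{thm:unique}.

\section{Preliminaries}

\subsection{Basic notations}

Elements of $F$ are reduced words, and $|u|$ is the length of $u$. An element
$f$ of the group ring $\mathbb{Q}F$ is also viewed as a finitely supported
function on $F$. If $P$ is a function on $F$, then $P\cdot f$ denotes the
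pointwise product. Products in the group ring are written without a dot.

A word has \emph{period} $p$ if any two of its letters at distance $p$ are
equal. Suppose that a reduced word has least period $p$ and length at least
$2p$. Its prefix of length $p$ is called its \emph{root}. The root is cyclically
reduced and not a proper power, and its $p$ cyclic rotations are distinct. We
use three standard facts (see \cite{MKS}, \cite{Serre} and \cite{Lot}
respectively).

(W1) Two commuting elements of $F$ are powers of a common element.

(W2) If $y\ne1$ and $v^{-1}yv$ are both cyclically reduced, then $v$ lies on the
axis of $y$ in the Cayley tree. That is, $v$ is a prefix of a positive power of
$y$ or of $y^{-1}$.

(W3) (Fine and Wilf) Let $y$ and $z$ be cyclically reduced and not proper
powers. If positive powers of $y$ and $z$ have a common prefix of length
$|y|+|z|$, then $y=z$.

\subsection{Signature}

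By Chen's identity, $S$ is the homomorphism from $F$ to the units of the algebra
of tensor series $T((\mathbb{Q}^r))$ given by $S(x_i)=\exp(\mathbf{e}_i)$. We
extend it linearly to $\mathbb{Q}F$. For real $d\ge0$, let $\pi_d$ be the
truncation to degrees at most $d$.

\begin{defn}
The \emph{order} $\ord(f)$ of $f\in\mathbb{Q}F$ is the lowest degree of a
non-zero term of $S(f)$, so that $\dep(u)=\ord(u-1)$. We write $g\sim_dh$ if
$\pi_dS(g)=\pi_dS(h)$, that is, if $\dep(g^{-1}h)>d$. The classes of this
congruence are called \emph{$d$-classes}. The space $\Pol_d$ of
\emph{polynomials of degree at most $d$} consists of the functions
$g\mapsto\ell(\pi_dS(g))$, where $\ell$ is a rational linear functional.
\end{defn}

The following properties are immediate from the standard identities for
signatures \cite{LCL,Reu}.

1. (Depth) Depth is invariant under conjugation, and
$\dep(uv)\ge\min(\dep u,\dep v)$. For $l\ne0$ we have $\dep(u^l)=\dep(u)$. By
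(W1), commuting non-trivial elements have equal depth.

2. (Shuffle product) $\Pol_d\Pol_e\subset\Pol_{d+e}$.

3. (Substitution) $S(g^{-1})$ is the image of $S(g)$ under a fixed linear map
that preserves degrees. Hence, if $P\in\Pol_d$ and $Z\in F$, the functions
$g\mapsto P(Zg)$ and $g\mapsto P(g^{-1}Zg)$ lie in $\Pol_d$.

4. (Moments) $\ord(f)>d$ if and only if $\sum_gf(g)P(g)=0$ for all
$P\in\Pol_d$. By the shuffle product,
\begin{equation}\label{eq:mult}
\ord(P\cdot f)\ge\ord(f)-d\qquad(P\in\Pol_d).
\end{equation}

5. (Progressions) Let $z$ have finite depth $e$. Since
$S(z^l)=\exp(l\log S(z))$, the map $l\mapsto P(gz^l)$ is a polynomial of degree
at most $d/e$ whenever $P\in\Pol_d$. Moreover, there is $\zeta\in\Pol_e$ with
$\zeta(gz)=\zeta(g)+1$ for all $g$: take a functional on the tensors of degree
$e$ that equals $1$ on the leading term of $S(z)-1$.

\begin{defn}
A \emph{weight of cost $\sigma$ and level $D$} is a finite product of
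polynomials $P_j\in\Pol_{d_j}$ with $\sum_j d_j\le\sigma$ and
$\max_j d_j\le D$.
\end{defn}

Such a weight is constant on each $D$-class, and multiplying by it lowers the
order by at most $\sigma$.

\begin{lem}\label{lem:classes}
Suppose that the support of $f$ meets exactly $s$ of the $d$-classes. Given $j$
of them, there is a weight of cost $jd$ and level $d$ that vanishes on these $j$
classes and on none of the other $s-j$. In particular, the restriction of $f$ to
one class has order at least $\ord(f)-(s-1)d$.
\end{lem}

\begin{proof}
A generic $P\in\Pol_d$ takes distinct values on the $s$ classes. Take the
product of the factors $P-\theta$, where $\theta$ runs over the values of $P$ on
the given classes.
\end{proof}

\subsection{Winding number}

Let $w=w_1\cdots w_n$ be reduced and put $g_t=w_1\cdots w_t$. The Fox
derivatives \cite{Fox} of $w$ are
\begin{equation}\label{eq:fox}
\partial_iw=\sum_{t:\,w_t=x_i}g_{t-1}-\sum_{t:\,w_t=x_i^{-1}}g_t .
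\end{equation}
They extend linearly to $\mathbb{Q}F$.

To see the link with \cite{BNQ}, let $r=2$, let $w$ be closed, and let
$\eta(x,y)$ be its winding number around the unit square with lower left corner
$(x,y)$. The image of $\partial_2w$ in $\mathbb{Z}^2$ is the jump
$\eta(x-1,y)-\eta(x,y)$. Its moment against a polynomial $P(x,y)$ is therefore
\[
\sum_{x,y}\eta(x,y)\bigl(P(x+1,y)-P(x,y)\bigr),
\]
which is the lattice form of Green's theorem. The first part of the next lemma
is the corresponding statement on the tree. Both parts are due to Fox, and we
include the short proofs.

\begin{lem}\label{lem:fox}
1. If $f\ne0$ and $\ord(f)\ge1$, then some $\partial_if$ is non-zero, and
$\ord(\partial_if)\ge\ord(f)-1$ for every $i$.

2. If $f\ne0$ is supported on words of length at most $\lambda$, then
$\ord(f)\le2\lambda$. Hence the vectors $\pi_{2\lambda}S(u)$ with
$|u|\le\lambda$ are linearly independent, and $\dep(u)\le2|u|$ for $u\ne1$.
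\end{lem}

\begin{proof}
1. The coefficients of $f$ sum to zero, so telescoping gives
$f=\sum_i(\partial_if)(x_i-1)$. Let $j=\min_i\ord(\partial_if)$. If $j$ is
finite, the term of degree $j+1$ in $S(f)$ is $\sum_iA_i\otimes\mathbf{e}_i$,
where $A_i$ is the term of degree $j$ in $S(\partial_if)$. This is non-zero, so
$\ord(f)\le j+1$.

2. We may take $\lambda$ to be an integer and use induction, the case
$\lambda=0$ being clear. We may assume $\ord(f)\ge2$. Choose
$f_1=\partial_if\ne0$. It is supported on words of length at most $\lambda$, and
those of length $\lambda$ end in $x_i^{-1}$. Now take a non-zero Fox derivative
$f_2$ of $f_1$ with respect to the basis $x_1^{-1},\ldots,x_r^{-1}$. For that
basis, a word ending in $x_i^{-1}$ contributes only proper prefixes. So $f_2$ is
supported on words of length at most $\lambda-1$, and
$\ord(f)\le\ord(f_2)+2\le2\lambda$.
\end{proof}

\begin{lem}\label{lem:sep}
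Let $Y$ be a set of words of length at most $\lambda$, and let $D\ge2\lambda$.
If $h\not\sim_Dy$ for all $y\in Y$, then there is a weight of cost $2D$ and
level $D$ that vanishes on $Y$ but not at $h$.
\end{lem}

\begin{proof}
We may assume that $Y$ is non-empty. By Lemma \ref{lem:fox} there are
$P_y\in\Pol_{2\lambda}$ with $P_y(y')=\delta_{yy'}$ for $y,y'\in Y$. Replacing
one of them by $1$ minus the sum of the others, we can assume $\sum_yP_y=1$ on
$F$. Choose $y$ with $P_y(h)\ne0$, and multiply $P_y$ by an element of $\Pol_D$
that vanishes at $y$ but not at $h$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{A shortest counterexample}

Let $A=11\cdot7^{2000}$ and define $c>0$ by $e^{3Ac^2}=1.001$. Put
$\Phi(n)=Cne^{-c\sqrt{\log n}}$, where $C\ge1$. This function is increasing on
the positive integers.

Suppose that the theorem fails for these constants, and let $w$ be a shortest
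counterexample. Write $n=|w|$ and $k=\dep(w)>\Phi(n)$. Since $k\le2n$, we can
force $n$ to exceed any given absolute constant by taking $C$ large. Set
\[
Q=\bigl\lceil e^{2c\sqrt{\log n}}\bigr\rceil,\qquad D_0=n/Q^A,\qquad
\kappa=1.001\,k .
\]
We have $k\ge nQ^{-1/2}$. We may therefore assume that
\begin{equation}\label{eq:large}
Q\ge10^4,\qquad 2Q^A\le e^{3Ac\sqrt{\log n}}\le\sqrt n,\qquad
(\log_2n+10)\frac nQ\le\frac{\kappa}{1000}.
\end{equation}

Let $u\in F$ satisfy $1\le|u|<n$. Then $\dep(u)\le\Phi(|u|)$, so
\begin{equation}\label{eq:min1}
\dep(u)<k .
\end{equation}
We also claim that
\begin{equation}\label{eq:min2}
\dep(u)\ge D_0\quad\Longrightarrow\quad |u|\ge n\dep(u)/\kappa .
\end{equation}
Indeed, Lemma \ref{lem:fox} gives $|u|\ge D_0/2$, so
$\sqrt{\log n}-\sqrt{\log|u|}\le3Ac$ by \eqref{eq:large}. Hence
$\Phi(|u|)/|u|\le1.001\,\Phi(n)/n\le\kappa/n$.

By \eqref{eq:min1}, $w$ is cyclically reduced. Extend its prefixes $g_t$ to all
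$t\in\mathbb{Z}$ by $g_{t+n}=wg_t$, so that $|g_t^{-1}g_{t'}|=|t-t'|$. We
identify the time $t$ with the point $g_t$.

Put $\mu_i=\partial_iw$. Each $\mu_i$ takes values in $\{0,\pm1\}$ and has order
at least $k-1$. The times in its support are distinct modulo $n$. We call
$t\in[0,n]$ a \emph{foot} if it lies in the support of some $\mu_i$. By
\eqref{eq:fox}, every edge $[t-1,t]$ of $w$ has a foot at one of its ends.

\begin{lem}\label{lem:spacing}
Let $t_1<\cdots<t_N$, $N\ge2$, lie in the support of $\mu_i$, and put
$t_{N+1}=t_1+n$. Suppose that $\dep(g_{t_j}^{-1}g_{t_{j+1}})\ge d\ge1$ for all
$j<N$. Then $N\le2n/d$. If also $d\ge D_0$, then $t_{j+1}-t_j\ge nd/\kappa$ for
all $j\le N$.
\end{lem}

\begin{proof}
The $N$ words $g_{t_j}^{-1}g_{t_{j+1}}$ have lengths in $[1,n)$, and their
product is conjugate to $w$. By \eqref{eq:min1} we have $d<k$, so the last of
them also has depth at least $d$. Now apply Lemma \ref{lem:fox} and
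\eqref{eq:min2}.
\end{proof}

Let $m=Q^{10}$. The \emph{blocks} are the $m$ intervals
$[\lfloor(j-1)n/m\rfloor,\lfloor jn/m\rfloor]$. Their lengths lie between
$n/(2m)$ and $2n/m$. The periods and the root of an interval are those of the
subword of $w$ that it carries.

If an interval $[t_0,t_1]$ has a root $y$, we call $Z=g_{t_0}yg_{t_0}^{-1}$ its
\emph{translation}. For $t\in[t_0,t_1]$, the element $g_t^{-1}Zg_t$ is the
rotation of $y$ by $t-t_0$ places.

\subsection{Rigid sets}

A large set of times that cannot be cut down efficiently by polynomials must
meet a periodic block.

\begin{lem}\label{lem:rigid}
Let $1\le d\le n/Q^{11}$, and let $T\subset[0,n]$ be a set of at least $n/(Qd)$
times. Suppose that, for every $D\in[1,n/Q^2]$, each $P\in\Pol_D$ with at least
$2QD/d$ zeros in $T$ vanishes on all of $T$. Then $T$ meets a block whose least
period is at most $3Qd$.
\end{lem}

\begin{proof}
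Let $V_D$ be the span of the vectors $\pi_DS(g_t)$, $t\in T$. By hypothesis, any
$2QD/d$ or more times of $T$ already span $V_D$. Hence
\begin{equation}\label{eq:dim}
\dim V_D\le3QD/d\qquad(d\le D\le n/Q^2).
\end{equation}

\emph{Step 1: a frequent increment.} At most $|T|/3$ of the gaps between
consecutive elements $t<t'$ of $T$ exceed $3Qd$. So at least $|T|/2$ gaps do
not. For these gaps, the vectors $\pi_{6Qd}S(g_t^{-1}g_{t'})$ lie in a space of
dimension at most $(\dim V_{6Qd})^2\le324Q^4$, by property 3 and Chen's
identity. By Lemma \ref{lem:fox}, the words $g_t^{-1}g_{t'}$ therefore take at
most $324Q^4$ values. So some word $u$ with $1\le|u|\le3Qd$ occurs in at least
$n/(648Q^5d)$ gaps.

\emph{Step 2: invariance.} Take $D=n/Q^7$. There are more than $2QD/d$ times
$t\in T$ with $g_tu\in T$. They span $V_D$, so $V_D$ is stable under right
multiplication by $\pi_DS(u)$. Thus
\[
\pi_DS(g_tu^l)\in V_D\qquad(t\in T,\ l\ge0).
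\]

\emph{Step 3: counting cosets.} Some interval $W$ of length $D/4$ contains at
least $|T|D/(5n)\ge D/(5Qd)$ elements of $T$. Suppose that they lie in $J$
distinct cosets $g_t\langle u\rangle$, and choose one time $t$ for each coset.
The elements $g_tu^l$ with $0\le l\le D/(4|u|)$ are distinct. After one left
translation they all have length at most $D/2$. By Lemma \ref{lem:fox} and
\eqref{eq:dim},
\[
\frac{JD}{4|u|}\le\frac{3QD}{d},\qquad\text{so}\qquad J\le\frac{12Q|u|}{d}.
\]
Hence one coset contains times $t_1<\cdots<t_N$ of $T$ with
\[
N\ge\frac{D}{60Q^2|u|}=\frac{n}{60Q^9|u|}\ge\frac{Q}{180}\ge4 .
\]

The subwords between consecutive $t_j$ are non-trivial powers of $u$, and they
concatenate without cancellation. So $u$ is cyclically reduced, the interval
$[t_1,t_N]$ has period $|u|$, and $t_{j+1}-t_j\ge|u|$. The distance from
$t_{\lceil N/2\rceil}$ to either end of this interval is at least
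\[
\frac{N|u|}{4}\ge\frac{n}{240Q^9}\ge\frac{2n}m .
\]
A block containing $t_{\lceil N/2\rceil}$ therefore lies in $[t_1,t_N]$ and has
period $|u|$.
\end{proof}

\subsection{Localising the winding function}

Let $\xi=1/300$.

\begin{prop}\label{prop:local}
There are an index $i$, a number $D\ge D_0$ and a $D$-class such that the
restriction of $\mu_i$ to this class is non-zero and has order at least
$(1-\xi)\kappa$.
\end{prop}

\begin{proof}
By \eqref{eq:large}, it is enough to find a non-zero restriction of order at
least
\begin{equation}\label{eq:goal}
k-\frac{\kappa}{1000}-(\log_2n+10)\frac nQ .
\end{equation}

The $2000$ ranges $(nQ^{-6b},\,3nQ^{1-b}]$, where $b=11\cdot7^j$ and
$0\le j<2000$, are disjoint. Fix $b$ so that at most $m/2000$ blocks have their
least period in the corresponding range. Call these blocks \emph{exceptional},
and set
\[
a=n/Q^{6b},\qquad D_1=n/Q^b .
\]
Note that $a/(3Q)\ge D_0$ and $mD_1\le n/Q$.

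Call a block \emph{fine} if its least period is at most $a$. A fine block has a
root $y$ and a translation $Z$. We say that a time $t$ is \emph{attached} to
this block if $g_t^{-1}Zg_t\sim_{D_1}y'$ for some rotation $y'$ of $y$.

\medskip
\noindent\emph{Case 1: some foot $t_0$ is attached to no fine block.}

Choose $i$ with $\mu_i(g_{t_0})\ne0$. For each fine block, apply Lemma
\ref{lem:sep} to the rotations of its root and to $h=g_{t_0}^{-1}Zg_{t_0}$, and
compose the resulting weight with $g\mapsto g^{-1}Zg$. The product of these
weights has level $D_1$ and cost $2mD_1\le2n/Q$. It vanishes on every fine block
but not at $t_0$. Let $f$ be its product with $\mu_i$.

We now repeat the following step. If the support of $f$ lies in one $D_1$-class,
we stop. Otherwise, let $d$ be the least integer for which the support meets
$s\ge2$ of the $d$-classes, so that $1\le d\le D_1$. If $sd>n/Q$, we also stop.
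If $sd\le n/Q$, we use Lemma \ref{lem:classes} to remove all these classes but
one with the fewest points of the support. This at least halves the support, so
it happens at most $\log_2n$ times.

If we stop for the first reason, then $f$ is a non-zero multiple of the
restriction of $\mu_i$ to a $D_1$-class, because all the weights used have level
$D_1$. Its order is at least \eqref{eq:goal}, and we are done.

Suppose then that we stop with $sd>n/Q$. The support lies in one $(d-1)$-class,
so it has at most $2n/d$ points by Lemma \ref{lem:spacing}. Mark each $d$-class
that contains more than $Q$ of these points. There are at most $2n/(Qd)$ such
classes.

If $3Qd>a$, also mark each class containing a point of the support that lies in
an exceptional block. In this situation $d\ge D_0$, so by Lemma
\ref{lem:spacing} a block contains at most $2\kappa/(md)+1$ points of the
support. Altogether, $d$ times the number of marked classes is at most
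\begin{equation}\label{eq:marked}
\frac{2n}{Q}+\frac{m}{2000}\Bigl(\frac{2\kappa}{m}+d\Bigr)
\le\frac{\kappa}{1000}+\frac{3n}{Q}.
\end{equation}

We claim that a weight of level $n/Q^2$ and cost $\kappa/1000+5n/Q$ reduces the
support to a non-empty set of at most $2Q$ points. If all $s$ classes are
marked, keep the smallest. It has at most $2n/(ds)\le2Q$ points, and the cost is
bounded by \eqref{eq:marked}.

Otherwise, remove the marked classes. Then, for as long as possible, multiply by
some $P\in\Pol_D$, with $1\le D\le n/Q^2$, that vanishes at $2QD/d$ or more
points of the current support but not at all of them. At most $2n/d$ points are
removed, so these polynomials have total cost at most $n/Q$.

Let $T$ be the final support. It avoids the fine blocks, and if $3Qd>a$ it also
avoids the exceptional blocks. Since $3Qd\le3nQ^{1-b}$, it meets no block of
least period at most $3Qd$. Lemma \ref{lem:rigid} now gives $|T|<n/(Qd)$. At a
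further cost of $n/Q$ we keep a single $d$-class. It is unmarked, so at most $Q$
points remain. This proves the claim.

Finally, restrict to one $D$-class meeting the support, where $D=n/Q^2$. This
costs at most $2n/Q$. All the weights used are constant on that class, so the
result is a non-zero multiple of the restriction of $\mu_i$ to it. Adding the
costs gives \eqref{eq:goal}.

\medskip
\noindent\emph{Case 2: every foot is attached to some fine block.}

\emph{Step 1: $w$ consists of few periodic pieces.} Label each foot by a fine
block to which it is attached. Suppose that feet $t<t'$ have the same label and
that $t'-t\le D_1/8$. Put $v=g_t^{-1}g_{t'}$. Then $v^{-1}yv\sim_{D_1}y'$ for two
rotations $y,y'$ of the root. As $|y'^{-1}v^{-1}yv|\le D_1/2$, Lemma
\ref{lem:fox} gives $v^{-1}yv=y'$. By (W2), the interval $[t,t']$ has a period
at most $a$.

Divide $[0,n]$ into at most $9Q^b$ integer intervals of length at most $D_1/8$.
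In each of them, cut at the first and the last foot of each label. We obtain at
most
\[
M=27Q^{b+10}
\]
pieces. A piece either lies between two feet as above, or has no foot in its
interior and hence has length at most $2$. So every piece has a period at most
$a$. Call a piece \emph{long} if its length is at least $2a$, and \emph{short}
otherwise.

The longest piece has length at least $n/M\ge10Ma$. Let $x_i^{\pm1}$ be its
first letter, and let $t_0$ be the foot that this letter contributes to $\mu_i$.
Let $z$ be the rotation of its root that starts at $t_0$. Choose $l$ with
$5a\le l|z|\le6a$. By periodicity, the points
\[
h_j=g_{t_0}z^{jl},\qquad 0\le j\le M,
\]
all lie in the support of $\mu_i$.

\emph{Step 2: keeping only progressions of step $z$.} To each piece we associate
a map $\phi:F\to F$ and a set $Y$ of words of length at most $2a$.
\begin{itemize}
\item For a short piece starting at time $t$, let $\phi(g)=g_t^{-1}g$, and let
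$Y$ be the set of prefixes of the piece.
\item For a long piece with translation $Z$, let $\phi(g)=g^{-1}Zg$, and let $Y$
be the set of rotations of its root other than $z$ and $z^{-1}$.
\end{itemize}
Let $D=28Ma$. For each piece there is at most one $j$ such that
$\phi(h_j)\sim_Dy$ for some $y\in Y$. To see this, suppose that $j<j'$ both have
this property, with $y,y'\in Y$, and put $v=z^{(j'-j)l}$. Then
$5a\le|v|\le6Ma$. By Lemma \ref{lem:fox} we get $yv=y'$ for a short piece and
$v^{-1}yv=y'$ for a long one. The first equation contradicts $|v|\ge5a$. The
second gives $y=z^{\pm1}$ by (W2) and (W3), contrary to the definition of $Y$.

There are at most $M$ pieces, so some $h_j$ has this property for none of them.
By Lemma \ref{lem:sep}, there is a weight $\Psi$ of level $D$ and cost
$\sigma=2MD$ that is non-zero at $h_j$ and vanishes on $\phi^{-1}(Y)$ for every
piece. Put $f=\Psi\cdot\mu_i\ne0$.

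The short pieces contribute nothing to $f$. In a long piece, only the times at
which the rotation of the root is $z$ or $z^{-1}$ survive. They form at most two
residue classes modulo $|z|$. By \eqref{eq:fox} and periodicity, $f$ is thus a
sum of at most $2M$ terms
\begin{equation}\label{eq:prog}
\pm\sum_{l\in I}\Psi(hz^l)\,hz^l ,
\end{equation}
where $h\in F$ and $I$ is an interval of integers.

\emph{Step 3: passing to the ends of the progressions.} Let $e=\dep(z)\le2a$ and
$q=\lfloor\sigma/e\rfloor+1$, and take $\zeta\in\Pol_e$ as in property 5.
Consider the group ring product $f'=f(1-z^{-1})^q$. It satisfies
$\ord(f')\ge\ord(f)$ and
\[
f'(g)=\sum_{j=0}^q(-1)^j\binom qj f(gz^j).
\]
The coefficients in \eqref{eq:prog} are polynomials in $l$ of degree less than
$q$. Each term therefore contributes at most $2q$ points to the support of $f'$.

Let $\zeta_*$ be the maximum of $\zeta$ on the support of $f$. Then $f$ and $f'$
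have the same restriction $f''\ne0$ to the set $\{\zeta=\zeta_*\}$. We obtain a
multiple of $f''$ from $f'$ by multiplying by at most $4Mq$ factors
$\zeta-\theta$. The cost is at most $4Mqe\le5M\sigma$.

The support of $f''$ has at most $2M$ points. Restrict $f''$ to one $D$-class
meeting this support, at a cost of at most $2MD=\sigma$. Both $\Psi$ and $\zeta$
are constant on this class, so we get a non-zero multiple of the restriction of
$\mu_i$ to it. The total cost is at most
\[
7M\sigma\le400M^3a=400\cdot27^3\,nQ^{30-3b}\le n/Q .
\]
Since $D\ge D_0$, this completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Fix the index $i$ and the class given by Proposition \ref{prop:local}. A
\emph{configuration} is the restriction $\nu$ of $\mu_i$ to a non-empty set of
points of its support in this class. Its \emph{size} $N$ is the number of these
points. Put $\omega(\nu)=\ord(\nu)/\kappa$. If $\omega(\nu)>0$, then the values
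of $\nu$ sum to zero, so $N$ is even.

Suppose that $N\ge2$. Let $d$ be the least depth of $g^{-1}g'$ over distinct
points $g,g'$ of $\nu$, and put $\delta=d/\kappa$. The restrictions of $\nu$ to
the $s\ge2$ $d$-classes that it meets are its \emph{parts}. Since $d>D_0$, Lemma
\ref{lem:spacing} shows that all gaps between the points of $\nu$, taken modulo
$n$, are at least $\delta n$. Together with Lemma \ref{lem:classes}, this gives
\begin{equation}\label{eq:parts}
\delta\le\frac1N,\qquad
\omega(\nu')\ge\omega(\nu)-(s-1)\delta\quad\text{for every part }\nu'.
\end{equation}

The next lemma is where we use that the values of $\nu$ are $\pm1$.

\begin{lem}\label{lem:newton}
1. If $\omega(\nu)>1/2$, then every part of $\nu$ has even size.

2. If $N\in\{2,4\}$, then $\omega(\nu)\le1-1/N$.
\end{lem}

\begin{proof}
1. Choose $P\in\Pol_d$ with distinct values on distinct parts. Since
$Nd/2\le\kappa/2<\ord(\nu)$, we have
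\[
\sum_g\nu(g)P(g)^j=0\qquad(0\le j\le N/2).
\]
The values of $P$ at the $N/2$ positive points and at the $N/2$ negative points
thus have the same first $N/2$ power sums. By Newton's identities they form the
same multiset. So each part has equally many positive and negative points.

2. If $N=2$, then $\ord(\nu)$ is $0$ or $d$, and $d\le\kappa/2$. If $N=4$ and
$\omega(\nu)>1/2$, there are two parts of size $2$, and \eqref{eq:parts} gives
$\omega(\nu)\le1/2+1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call a configuration of size $N\ge2$ \emph{tight} if $\omega(\nu)\ge1-\xi-1/N$.
Suppose that $\nu$ is tight and $N\ge4$. Its parts have even size. If $\beta$ is
the least of these sizes, then $s\le N/\beta$, and \eqref{eq:parts} gives
\[
\omega(\nu')\ge1-\xi-s/N\ge1-\xi-1/\beta
\]
for every part $\nu'$. So all the parts of size $\beta$ are tight.

The configuration given by Proposition \ref{prop:local} is tight, and by Lemma
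\ref{lem:newton} it has size at least $6$. Let $\nu$ be a tight configuration
whose size $N$ is least subject to $N\ge6$. Then $\beta\in\{2,4\}$. Applying
Lemma \ref{lem:newton} and \eqref{eq:parts} to a part of size $\beta$, we find
\begin{equation}\label{eq:tight}
(s-1)\delta\ge\frac1\beta-\frac1N-\xi .
\end{equation}
Inserting $\delta\le1/N$ gives $N-s\beta\le4\xi N$. Inserting instead
$s-1\le N(1/\beta-1/N)$, and using $1/\beta-1/N\ge1/(2\beta)\ge1/8$, gives
$N\delta\ge1-8\xi$.

A part of size $\beta'>\beta$ satisfies $\beta'\le3(\beta'-\beta)$. Such parts
therefore contain at most $3(N-s\beta)\le12\xi N$ points in all. The remaining
points lie in tight parts of size $2$ or $4$, and a tight configuration of size
$4$ has two tight parts of size $2$. Hence at least $(1-12\xi)N$ points of $\nu$
are arranged in disjoint pairs $\{g,g'\}$ with
\[
\dep(g^{-1}g')\ge(\tfrac12-\xi)\kappa .
\]

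Let $X\subset\mathbb{Z}$ be the set of times congruent modulo $n$ to a paired
point. All gaps of $X$ are at least $\delta n$. So consecutive elements $t<\tau$
of $X$ satisfy
\begin{equation}\label{eq:dense}
\frac{\tau-t}{n}\le1-\bigl((1-12\xi)N-1\bigr)\delta
\le1-\Bigl(\frac56-12\xi\Bigr)(1-8\xi)\le\frac16+20\xi .
\end{equation}

For $t\in X$, let $t'\in(t,t+n)$ be the time congruent to its partner, and put
$h_t=g_{t'}g_t^{-1}$. Lemma \ref{lem:spacing}, applied to the pair, gives
$|t'-t-n/2|\le\xi n$. As $\dep(w)\ge\kappa/2$, we also have
$\dep(h_t)\ge(\frac12-\xi)\kappa$.

Let $t<\tau$ be consecutive in $X$. The element $h_\tau^{-1}h_t$ is conjugate to
\[
u=(g_{\tau'}^{-1}g_{t'})(g_t^{-1}g_\tau).
\]
Thus $\dep(u)\ge(\frac12-\xi)\kappa\ge D_0$. On the other hand, by
\eqref{eq:dense},
\[
|u|\le2(\tau-t)+2\xi n\le\Bigl(\frac13+42\xi\Bigr)n<\Bigl(\frac12-\xi\Bigr)n .
\]
By \eqref{eq:min2} this forces $u=1$. So $h_t$ has the same value $h$ for all
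$t\in X$.

Since $h_{t+n}=wh_tw^{-1}$, the element $h$ commutes with $w$. It is conjugate
to the word $g_t^{-1}g_{t'}$, whose length lies in $[1,n)$. Property 1 gives
$\dep(h)=k$, whereas \eqref{eq:min1} gives $\dep(h)<k$. This contradiction
proves the theorem.
\end{proof}

\begin{rem}
Characteristic zero is essential. Under the Magnus expansion
$x_i\mapsto1+\mathbf{e}_i$ modulo a prime $p$, the word $x_1^{p^j}$ has depth
equal to its length. The linear bound is therefore sharp modulo each fixed
prime.
\end{rem}

\section{Uniqueness of signature}

\begin{proof}[Proof of Corollary \ref{cor:girth}]
We may assume $k\ge2$. Let $w\in\gamma_k$ have length $n\ge1$. Then
$\dep(w)\ge k$, so $n\ge k/2$ by Lemma \ref{lem:fox}, and hence
$\sqrt{\log n}\ge\sqrt{\log k}-1$. By Theorem \ref{thm:main},
\[
n\ge C^{-1}k\,e^{c\sqrt{\log n}}\ge C^{-1}e^{-c}\,k\,e^{c\sqrt{\log k}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
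Suppose that $u\ne v$. Then $u^{-1}v$ is a non-trivial element of $F$ of length
at most $2L$. By Chen's identity, $S(u)$ and $S(v)$ differ in degree
$\dep(u^{-1}v)$. By Theorem \ref{thm:main}, this degree is at most
$\Phi(2L)\le2CL\,e^{-c\sqrt{\log L}}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BNQ} H. Boedihardjo, H. Ni and Z. Qian, Uniqueness of signature for
simple curves, \emph{J. Funct. Anal.} 267 (2014), 1778--1806; arXiv:1304.0755.

\bibitem{Bor} P. Borwein, \emph{Computational Excursions in Analysis and Number
Theory}, Springer, 2002.

\bibitem{Chen} K.T. Chen, Integration of paths: a faithful representation of
paths by noncommutative formal power series, \emph{Trans. Amer. Math. Soc.} 89
(1958), 395--407.

\bibitem{El} A. Elkasapy, A new construction for the shortest non-trivial
element in the lower central series, arXiv:1610.09725.

\bibitem{ET} A. Elkasapy and A. Thom, On the length of the shortest non-trivial
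element in the derived and the lower central series, \emph{J. Group Theory} 18
(2015), 793--804.

\bibitem{Fox} R.H. Fox, Free differential calculus I: Derivation in the free
group ring, \emph{Ann. of Math.} 57 (1953), 547--560.

\bibitem{FA} R. Fulek and S. Avvakumov, A note on the picture-hanging puzzle,
preprint, 2018.

\bibitem{GG} P. Gartside and S. Greenwood, Brunnian links, \emph{Fund. Math.}
193 (2007), 259--276.

\bibitem{HL} B. Hambly and T. Lyons, Uniqueness for the signature of a path of
bounded variation and the reduced path group, \emph{Ann. of Math.} 171 (2010),
109--167.

\bibitem{KLS} G. K\'os, P. Ligeti and P. Sziklai, Reconstruction of matrices
from submatrices, \emph{Math. Comp.} 78 (2009), 1733--1747.

\bibitem{KR} I. Krasikov and Y. Roditty, On a reconstruction problem for
sequences, \emph{J. Combin. Theory Ser. A} 77 (1997), 344--348.

\bibitem{Lot} M. Lothaire, \emph{Combinatorics on Words}, Addison-Wesley, 1983.

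\bibitem{LCL} T. Lyons, M. Caruana and T. L\'evy, \emph{Differential Equations
Driven by Rough Paths}, Lecture Notes in Mathematics 1908, Springer, 2007.

\bibitem{MKS} W. Magnus, A. Karrass and D. Solitar, \emph{Combinatorial Group
Theory}, Interscience, 1966.

\bibitem{MP} J. Malestein and A. Putman, On the self-intersections of curves
deep in the lower central series of a surface group, \emph{Geom. Dedicata} 149
(2010), 73--84.

\bibitem{Reu} C. Reutenauer, \emph{Free Lie Algebras}, Oxford University Press,
1993.

\bibitem{STT} W. Schachermayer, J. Teichmann and V. Tissot-Daguette, An
elementary proof of the Hambly--Lyons uniqueness theorem, arXiv:2609.12283.

\bibitem{Serre} J.-P. Serre, \emph{Trees}, Springer, 1980.

\end{thebibliography}

\end{document}
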